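\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\df}{def}

\title{Unique Ergodicity and Bernoulli Property}
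\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Bernoulli shift of finite positive entropy is isomorphic to a $C^\infty$ diffeomorphism of a closed manifold whose only invariant probability measure is the volume. The manifold can have any dimension $d\ge8$. So in conservative smooth dynamics the strongest form of randomness is compatible with uniform distribution of every orbit, and it does not force the gluing orbit property or even the approximate product property.
\end{abstract}

\maketitle

\section{Introduction}

Sun \cite{Sun19} proved that a system with the gluing orbit property has positive topological entropy unless it is minimal. With Herman's diffeomorphism \cite{Herman} in mind, he asked whether such a system can be minimal and have positive entropy at the same time. He later showed that it cannot \cite{Sun20}. He also showed that under the weaker approximate product property, positive entropy is equivalent to the existence of more than one invariant measure \cite{SunUE}. Behind these results is a problem raised by Herman and Katok in the late 1970s: does smoothness alone have the same effect? As Katok put it, is chaos compatible with uniform distribution? See \cite[p.~141]{Ka80} and \cite{Ka08}.

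Without smoothness it is, both for subshifts \cite{HK,Kr} and for homeomorphisms of manifolds \cite{BCL}. It is not for smooth diffeomorphisms of surfaces \cite{Ka80}, nor for smooth skew products with surface fibers over a base of zero entropy \cite{Sun08}. Herman's example is minimal and has positive entropy, but it has many invariant measures, and an irrational rotation as a factor. The closest result is that of Lin and Tian \cite{LT}, who disproved Katok's intermediate entropy conjecture. They embed a strictly ergodic subshift in a $C^\infty$ diffeomorphism whose other ergodic measures sit on fixed points. Their measure of positive entropy lives on a Cantor set and is not the only invariant measure.

Among volume preserving diffeomorphisms there are two classical families of examples. Approximation by conjugation \cite{AK,FH} gives uniquely ergodic ones, of zero entropy. The constructions in \cite{Ka79,DP} give Bernoulli ones, which contain horseshoes. We show that the two properties can hold together.

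\begin{theorem}\label{main}
For every $d\ge8$ there is a closed connected manifold $M$ of dimension $d$, with a volume $\mu$, that has the following property. For every $h>0$ there is a $C^\infty$ diffeomorphism $F$ of $M$ such that
\begin{enumerate}
\item $\mu$ is the only $F$-invariant Borel probability measure;
\item $(M,\mu,F)$ is isomorphic to the Bernoulli shift of entropy $h$.
\end{enumerate}
\end{theorem}

Here a volume is a probability measure with a smooth positive density. Our manifolds are not orientable. The theorem answers the question of Herman and Katok with ``chaos'' meaning the Bernoulli property and ``uniform'' referring to the volume. Since $\mu$ has full support, the theorem and \cite{Sun20,SunUE} give the following.

\begin{corollary}
There are volume preserving $C^\infty$ Bernoulli diffeomorphisms that are minimal, have no invariant measure of entropy less than the topological entropy, and have neither the gluing orbit property nor the approximate product property.
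\end{corollary}

Our method does not reach the dimensions $3\le d\le7$ or the real analytic category.

There are two difficulties. First, positive entropy of the volume provides whole unstable manifolds of orbits, and those with wrong statistics must be neutralized by $C^\infty$ small perturbations. We let such orbits drift quickly along a circle into a region where they are delayed, and we make that region equidistributed. The drift takes only finitely many values up to a coboundary, so that the same circle can be used again at every stage. Second, each approximation by conjugation creates slowly varying deterministic factors, and a Bernoulli system has none. We remove them by random waiting times and by diffusion.

The Baire category scheme is that of Fathi and Herman \cite{FH}. Slowing a hyperbolic system down to a flat zero comes from Katok \cite{Ka79}. A drift along a circle is used to remove invariant measures in \cite{LT}. Exchanging two opposite exponents by an involution is an idea from Walters' non-uniform cocycles \cite{Wal}. The last part uses Ornstein's theory \cite{Orn}, in the form of Shields' almost block independence \cite{Sh} and in the spirit of Thouvenot's relative theory \cite{Th}.

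Section 2 collects the tools. Section 3 introduces a class of flows and controls their invariant measures, and Section 4 studies their mixing. In Section 5 they are assembled into a space of diffeomorphisms. We prove that unique ergodicity is generic in this space in Section 6, and that the Bernoulli property is generic in Section 7.

\section{Preliminaries}

Let $\TT=\RR/\ZZ$. Convergence of maps and vector fields is in the $C^\infty$ topology. The flow of a vector field $Y$ is $Y^t$, and its zero set is $Z(Y)$. We often use that a limit of invariant measures of converging systems is invariant for the limit system. Entropies $h(F)$ and $h(F,Q)$ are taken with respect to the volume.

\begin{proposition}[\cite{Mo}, \cite{AK}]\label{moser}
Let $\Omega$ be a connected manifold of dimension at least two, with a volume.
\begin{enumerate}
\item Any volume that agrees with the given one outside a compact set is its image under a compactly supported diffeomorphism. A smooth path of such volumes starting at the given one is realized by an isotopy.
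\item Every measure preserving bijection of $\Omega$ is a limit in measure of compactly supported volume preserving diffeomorphisms.
\end{enumerate}
\end{proposition}

\begin{proposition}[Yomdin's theory; see \cite{New,Buz}]\label{yomdin}
Let $F$ be a volume preserving $C^\infty$ diffeomorphism of a closed manifold, and $\eta>0$. There is $r>0$ such that $h(F')\le h(F',Q)+\eta$ for all volume preserving $F'$ near $F$ and all finite partitions $Q$ of diameter less than $r$. In particular, $F\mapsto h(F)$ is upper semi-continuous.
\end{proposition}

The next lemma is a variant of the main step in \cite{FH}.

\begin{lemma}\label{loop}
Let $\Omega$ be as in Proposition \ref{moser}, $K\subset\Omega$ compact, $f$ bounded and continuous, and $\ep>0$. There is a smooth loop $(h_t)_{t\in\TT}$ of volume preserving diffeomorphisms, supported in a common compact set, such that
$$\Big|\int f(h_tx)\,dt-\int f\Big|<\ep\quad\text{for every }x\in K.$$
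\end{lemma}

\begin{proof}
Consider the group generated by the flows of compactly supported divergence free fields. The element of least norm in the $L^2$-closed convex hull of the functions $f\circ g$ is invariant under this group. The group contains local translations, so this element is the constant $\int f$. Hence some finite convex combination $f_1$ is as close to $\int f$ in $L^1$ as we wish.

Take finitely many of these fields that span the tangent spaces along $K$. Let $g_v$ be the composition of their flows, with the times $v$ uniformly distributed in a small cube. For $x\in K$ the laws of $g_vx$ have uniformly bounded densities. So $\int f_1(g_vx)\,dv$ is uniformly close to $\int f$ on $K$. Replace this integral by a Riemann sum. Then take a loop that spends almost all its time at the finitely many diffeomorphisms involved, in the right proportions.
\end{proof}

For a continuous function $\varphi$ on $\Omega\times\TT$ we have, uniformly on compact sets,
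\begin{equation}\label{fast}
\lim_{n\to\infty}\int\varphi(h_{nt}x,t)\,dt=\iint\varphi(h_{t'}x,t)\,dt'\,dt.
\end{equation}

Now let $F$ be an automorphism of a standard probability space, not necessarily ergodic. An \emph{observable} $X$ is a measurable function with finitely many values, identified with a partition. We write $X_i=X\circ F^i$, $X_i^j=(X_i,\dots,X_j)$, and $X_{\le0}$ for the past. The distance $\bar d$ between two laws of words of length $N$ is the least expected proportion of disagreements in a coupling. It is convex in each argument.

Let $\cP_n$ be the set of laws that are products over some partition of the coordinates into intervals of length at most $n$. Marton's inequality \cite{Mar} says that
\begin{equation}\label{marton}
\bar d(\nu,\pi)^2\le\frac n{2N}H(\nu\,\|\,\pi)\quad\text{for }\pi\in\cP_n,
\end{equation}
where $H(\nu\,\|\,\pi)$ is the relative entropy.

\begin{definition}
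The \emph{defect} of $X$ relative to an invariant $\sigma$-algebra $\cZ$ is
$$\df(F,X\mid\cZ)=\inf_n\limsup_{N\to\infty}\EE\,\bar d\big(\law(X_1^N\mid\cZ),\cP_n\big).$$
We omit $\cZ$ when it is trivial.
\end{definition}

Changing $X$ on a set of measure $\ep$ changes the defect by at most $\ep$. Replacing $X$ by a function of $X$ and of $\cZ$-measurable variables does not increase it. If a $\sigma$-algebra $\cG$ contains $X_{\le0}$ and $\nu$ is a fixed law, then
\begin{equation}\label{vwb}
\df(F,X)\le\EE\,\bar d\big(\law(X_1^n\mid\cG),\nu\big).
\end{equation}
Indeed, by convexity we may take $\cG=X_{\le0}$, and then couple with independent copies of $\nu$, one block after another. There is a converse.

\begin{lemma}\label{converse}
If $\df(F,X\mid\cZ)<\ep$, then for all large $N$,
$$\EE\,\bar d\big(\law(X_1^N\mid X_{\le0},\cZ),\law(X_1^N\mid\cZ)\big)<2\ep.$$
\end{lemma}

\begin{proof}
Given $\cZ$, couple $X_1^N$ optimally with a word $\hat X$ whose law is nearest in $\cP_n$. Make $\hat X$ independent of $X_{\le0}$ given $X_1^N$ and $\cZ$. Given $\cZ$, the mutual information of $\hat X$ and $X_{\le0}$ is at most that of $X_1^N$ and $X_{\le0}$, which is $H(X_1^N\mid\cZ)-Nh(F,X\mid\cZ)=o(N)$. By \eqref{marton}, conditioning on $X_{\le0}$ moves the law of $\hat X$ by $o(1)$ on average. Apply the triangle inequality.
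\end{proof}

\begin{proposition}[\cite{Orn}; for (3) see also \cite{LLS}]\label{ornstein}\
\begin{enumerate}
\item A process $(X_i)$ is Bernoulli if and only if it is very weak Bernoulli, that is, $\inf_n\EE\,\bar d(\law(X_1^n\mid X_{\le0}),\law(X_1^n))=0$. Factors and increasing limits of Bernoulli systems are Bernoulli, and Bernoulli systems of equal entropy are isomorphic.
\item If stationary processes converge in distribution to a Bernoulli process, and the lower limit of their entropies is at least its entropy, then they converge to it in $\bar d$.
\item A special flow over a Bernoulli shift on a finite alphabet is Bernoulli if its roof depends on one coordinate and takes two values with irrational ratio.
\end{enumerate}
\end{proposition}

Item (2) is usually stated for ergodic processes. The general case follows because most ergodic components converge both in distribution and in entropy. By (1), \eqref{vwb} and Lemma \ref{converse}, a process is Bernoulli if and only if its defect is zero.

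\section{Flows with Walls}

Let
$$A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad R=\begin{pmatrix}1&0\\-1&-1\end{pmatrix}.$$
Then $R^2=I$ and $ARA=R$. Fix linear coordinates $(y_1,y_2)$ in which $A=\operatorname{diag}(\Lambda,\Lambda^{-1})$ with $\Lambda>1$. Let $P$ be the quotient of $\TT^2\times\RR\times\TT$ by $(u,s+1,c)\sim(Au,s,c)$, with Lebesgue measure $m$. It carries the involution
$$\sigma(u,s,c)=(Ru,-s,-c).$$
We identify the section $\{s=0\}$ with $\TT^3$ and write its points as $x=(u,c)$. In this section, maps and functions on $P$ are described for $0\le s\le\frac12$ and extended by $\sigma$-symmetry.

For a smooth map $\pi:P\to P$ and a vector field $V$, put $\pi^\sharp V=\operatorname{adj}(D\pi)(V\circ\pi)$. This is the pull-back of the flux form of $V$. So it preserves divergence free fields, and $(\pi_1\pi_2)^\sharp=\pi_2^\sharp\pi_1^\sharp$. An orientation preserving diffeomorphism $\Phi$ with $\Phi_*m=\varrho m$ conjugates $\Phi^\sharp V$ to $V/\varrho$.

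\begin{definition}
A \emph{wall} has a product chart $(r,\zeta)$, in which $s$ ranges over an open interval $I$, and a \emph{base} $W$ in the $\zeta$-space. Below, $I_0\subset I$ is a compact interval. There are two kinds of walls.
\begin{enumerate}
\item A \emph{gate} has $I\subset(\frac18,\frac14)$, $r=c-g(u)$ for a smooth function $g:\TT^2\to\RR$, $\zeta=(u,s)$, and $W=\TT^2\times I_0$.
\item A \emph{screen} has $I\subset(\frac14,\frac12)$, local coordinates $(r,r')$ on $\TT^2$, $\zeta=(r',s,c)$, and $W=[r_1,r_2]\times I_0\times\TT$.
\end{enumerate}
A wall also has a \emph{collapse}. This is a smooth map $(r,\zeta)\mapsto(\chi(r,\zeta),\zeta)$, equal to the identity outside a compact subset of the chart, with $\partial_r\chi\ge0$. We require that $\partial_r\chi$ vanishes exactly on a set $[-a,a]\times W$ with $a>0$, called the \emph{plateau}, and that $\chi=0$ there. For a screen, $\chi$ does not depend on $c$.
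\end{definition}

Collapses exist. Take $\chi=(1-b(\zeta))r+b(\zeta)\chi_0(r)$, where $\chi_0$ is a one-dimensional collapse and the bump function $b$ equals $1$ exactly on $W$.

Consider finitely many walls with disjoint intervals $I$, and let $\pi$ be the composition of their collapses. A \emph{drift} is a function
$$w(u,s)=b_0+\sum_{\text{screens}}\big(b^+\one_{r\ge0}+b^-\one_{r\le0}\big).$$
Here $b_0$ is smooth and supported in $\frac14<s<\frac12$. Each $b^\pm$ is smooth, with compact support in the part of its chart where $\zeta\in\operatorname{int}W$. The \emph{cocycle} of $w$ is
$$\psi=\int_0^1w\,ds=\psi^++\psi^+\circ RA,\qquad\text{where }\psi^+=\int_0^{1/2}w\,ds.$$
Put
$$V=\partial_s+w\partial_c,\qquad G(u,c)=(Au,c+\psi(u)).$$

Let $\cE$ be the algebra generated by $C^\infty(\TT^2)$ and the indicators of smooth closed discs. Every $e\in\cE$ has finitely many smooth \emph{branches}, obtained by replacing the indicators by $0$ or $1$. At each point $e$ equals one of its branches.

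\begin{definition}\label{class}
The class $\cY$ consists of the fields $Y=\Phi^\sharp\pi^\sharp V$, where $\Phi$ is a diffeomorphism that commutes with $\sigma$ and is the identity on $|s|\le\frac1{16}$, and the following conditions hold.
\begin{enumerate}[(a)]
\item There are a \emph{first} and a \emph{second} screen at the origin of $\TT^2$, with $(r,r')=(y_1,y_2)$ and $(y_2,y_1)$ respectively, and $r_1<0<r_2$. On the first, $b^\pm=0$.
\item $\psi=\phi+e\circ A-e$ with $\phi,e\in\cE$. Here $\phi$ takes values in $\frac1q\ZZ$ for some integer $q\ge1$, $e\circ R=-e$, and $e$ agrees on a nonempty open set with the function $g$ of some gate.
\item Put $\xi(u,c)=c-e(u)$. There is $T$ such that whenever $\xi(x)\in\frac1q\ZZ$, one of the points $G^nx$, $0\le n<T$, lies on the graph $c=g(u)$ of a gate.
\end{enumerate}
\end{definition}

The class is nonempty: take $w=e=0$, $q=T=1$, the two screens, and one gate with $g=0$. Condition (b) makes $\xi$ a first integral of $G$ modulo $\frac1q$. Condition (c) says that the gates stop every orbit on one of its levels.

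\begin{lemma}\label{basic}
Every $Y\in\cY$ is smooth and divergence free, and $\sigma_*Y=-Y$. The set $\Phi(Z(Y))$ is the union of the plateaus. If $\nu$ is an invariant probability, then $\nu=\nu^\circ\times ds$ on $|s|<\frac1{16}$ for a $G$-invariant measure $\nu^\circ$. On $P\setminus Z(Y)$ the measure $\nu$ is the suspension of $\nu^\circ$ under the return time $\tau\ge\frac18$. In particular, $\int\tau\,d\nu^\circ\le1$ and $h(Y^1)=\ln\Lambda$.
\end{lemma}

\begin{proof}
We may take $\Phi$ to be the identity. The field $\pi^\sharp\partial_s$ is smooth. It vanishes on the plateaus, where $D\pi$ is singular and fixes $\partial_s$. In a screen we have $\pi^\sharp\partial_c=(\det D\pi)\partial_c$ and
\begin{equation}\label{smooth}
\big((b^\pm\one_{\pm r\ge0})\circ\pi\big)\det D\pi=\one_{\pm r\ge0}\,(b^\pm\circ\pi)\det D\pi.
\end{equation}
This function is independent of $c$. It is smooth because it vanishes for $|r|\le a$. So $Y$ is smooth and divergence free, and the symmetry is clear.

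Off the plateaus, $\pi$ is an embedding that preserves $s$ and takes $Y$ to a positive multiple of $V$. So $s$ increases strictly there, recurrent orbits cross the section infinitely often, and the return map is $G$ wherever it is defined. Finally, $m^\circ$ is Lebesgue measure and $G$ is a circle extension of $A$, so Abramov's formula gives the entropy.
\end{proof}

\begin{lemma}\label{shrink}
Let $Y\in\cY$ and $\eta>0$. There are a compact set $K\subset\operatorname{int}Z(Y)$ with $m(K)<\eta$ and a sequence $Y_j\to Y$ in $\cY$ with $Z(Y_j)=K$.
\end{lemma}

\begin{proof}
For each wall take a collapse $\tilde\chi$ whose plateau is very thin in $r$ and lies in the interior of the old one. Keep its base large enough for the conditions on $b^\pm$ and for (a). Then $(1-\frac1j)\chi+\frac1j\tilde\chi$ is a collapse with the plateau of $\tilde\chi$. The fields converge by \eqref{smooth}.
\end{proof}

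Our main operation is to \emph{open} a gate or the first screen. Note that $V$ is smooth over its interval. For $0<\beta<1$, let $\pi_\beta$ be defined by $(1-\beta)\chi+\beta r$. It is a diffeomorphism, equal to $(r,\zeta)\mapsto(\beta r,\zeta)$ on the plateau. Put finitely many new walls in the interior of the plateau, over disjoint intervals, and let $\pi'$ be the composition of their collapses. Let $\Psi$ be any diffeomorphism supported in the same interior. We replace the old collapse by
$$\pi_\beta\pi'\Psi=(\pi_\beta\pi'\pi_\beta^{-1})(\pi_\beta\Psi).$$
The first factor collapses the images of the new walls under $\pi_\beta$. The second factor is absorbed in $\Phi$.

If $\pi'$ and $\Psi$ are fixed and $\beta\to0$, \emph{the new field tends to the old one}. Indeed, $(\pi'\Psi)^\sharp\pi^\sharp V=\pi^\sharp V$, because $\pi^\sharp V$ vanishes on the plateau.

By Proposition \ref{moser}, the choice of $\Psi$ lets us prescribe the density $\varrho$ of $(\Psi\Phi)_*m$ in the old plateau, subject only to its total mass and its values near the boundary. In the plateau of an opened gate, away from the new walls, $\Psi\Phi$ conjugates the new field to $(\beta/\varrho)\partial_s$.

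Call a drift \emph{positive} if its cocycle is $v+\tilde e\circ A-\tilde e$, where $v,\tilde e\in\cE$, $\tilde e\circ R=-\tilde e$, and $v$ takes positive integer values. A bump function of $s$ gives a positive drift with $v=2$ and $\tilde e=0$, which we call the \emph{constant drift}.

\begin{lemma}\label{read}
Let $Y\in\cY$, $j\in\ZZ^+$, and let $K\subset\TT^2$ be compact with area less than $1/j$. By opening the first screen we get fields in $\cY$, arbitrarily close to $Y$, whose walls admit a positive drift with $v\ge j$ on $K$ and $\int v\le4$.
\end{lemma}

\begin{proof}
The stable and unstable lines of the origin are dense. So we can cover $K$ by finitely many small rectangles with sides on these lines and total area less than $1/j$. For large $n$, $A^n$ takes all stable sides into the segment $\{r=0,\ r_1<r'<r_2\}$ of the first screen. Likewise $A^{-n}$ takes all unstable sides into that of the second screen.

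For the image of each stable side, draw a smooth U-shaped arc in the plateau of the first screen. It starts and ends with short pieces of the images of the two adjacent unstable sides, and joins them on the side of $\{r=0\}$ opposite to the rectangle. Open the first screen. As new walls insert a new first screen and a screen along each arc, whose base contains the curved part in its interior.

The map $\pi_\beta$ squeezes the arcs towards $\{r=0\}$. Their images under $A^{-n}\pi_\beta$, together with the unstable sides, bound smooth closed discs $D_i$ that contain the rectangles. For small $\beta$ their total area is less than $1/j$. Put $v^+=1+j\sum\one_{D_i}$.

By a partition of unity, $v^+$ is a smooth function plus finitely many terms $(b\one_{\pm r\ge0})\circ A^{\pm n}$. Each $b$ is smooth and supported over the interior of the base of the second screen or of a screen along an arc. Omitting $A^{\pm n}$ from these terms gives a function
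$$\psi^+=v^++e^+\circ A-e^+,\qquad e^+\in\cE.$$
Multiply each term of $\psi^+$ by a bump function of $s$ with integral one and suitable support. This gives a drift. Since $ARA=R$, its cocycle has the required form, with $v=v^++v^+\circ RA$ and $\tilde e=e^+-e^+\circ R$.
\end{proof}

Next we add a small multiple of a positive drift $\tilde w$ to a field $Y\in\cY$. Let $\tilde e_l$ be the branches of $\tilde e$, and put
$$D=T\max v+\max_l\|\tilde e_l\|_\infty,\qquad\delta=\frac1{qN}.$$
On the plateau of each gate use the coordinate $y=4Dr/a$. Open the gate with $\beta=4D\delta/a$, so that $\pi_\beta$ sends the level $y$ to $c=g(u)+\delta y$. Insert new gates along all the graphs
$$y=i+\tilde e_l(u),\qquad i=0,1,\dots,T\max v,$$
over the first half of $I_0$. Choose the new collapses and the density $\varrho$ independently of $N$. Replace $w$ by $w+\delta\tilde w$, and call the resulting field $Y_N$.

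\begin{lemma}\label{drift}
For large $N$ we have $Y_N\in\cY$, and $Y_N\to Y$.
\end{lemma}

\begin{proof}
The gates and the drifts occupy disjoint ranges of $s$, so the convergence follows from the discussion above. Condition (a) is unchanged. Condition (b) holds with $qN$, $\phi+\delta v$ and $e+\delta\tilde e$.

Let $G'$ and $\xi'$ be the new return map and first integral. Suppose that $\xi'(x)\in t+\frac1q\ZZ$. Apply (c) to the point $(u,c-\delta\tilde e(u)-t)$. We get $n<T$ and an old gate $g$ such that, with $u_n=A^nu$,
\begin{equation}\label{hit}
G'^nx=\Big(u_n,\ g(u_n)+t+\delta\sum_{i<n}v(A^iu)+\delta\tilde e(u_n)\Big).
\end{equation}
Modulo $\frac1q$, each iterate of $G'$ adds $\delta v$ to $\xi'$. So an orbit with $\xi'\in\delta\ZZ$ reaches, within $N$ steps, a value $t=i\delta$ with $0\le i<\max v$. By \eqref{hit} it then meets a new gate in fewer than $T$ steps. This proves (c).
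\end{proof}

\begin{proposition}\label{select}
For every $Y\in\cY$ there is a sequence $Y_j\to Y$ in $\cY$ with the following property. If $\nu_j$ is an invariant probability of $Y_j$, then every accumulation point of $(\nu_j)$ is a multiple of $m$ on $P\setminus Z(Y)$.
\end{proposition}

\begin{proof}
The map $\nu\mapsto\nu^\circ$ is continuous. By Lemma \ref{basic}, we need every limit of $(\nu_j^\circ)$ to be a multiple of Lebesgue measure.

\emph{Step 1: the projection to $\TT^2$.} Let $(\varphi_i)$ be dense among the continuous functions on $\TT^2$ with mean zero. Choose $n_j$ so that
$$K_j=\Big\{u:\max_{i\le j}\Big|\frac1{n_j}\sum_{n<n_j}\varphi_i(A^nu)\Big|\ge\frac1j\Big\}$$
has area less than $1/j$. Apply Lemma \ref{read} to $K_j$, and then Lemma \ref{drift}, to get a field $Y_j$ within $1/j$ of $Y$.

In doing so choose $\varrho$ as follows. Since $\int v\le4$, there is a smooth positive probability density $p$ on $\TT^2$ with
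$$p\ge\frac1{8T}\sum_{n<T}v\circ A^{-n}.$$
Take $\varrho\ge c_0p(u)$ for $|y|\le2D$ and $s$ in a fixed subinterval of the second half of $I_0$. This is possible with $c_0>0$ depending only on $Y$. The return time of $Y_j$ then satisfies
\begin{equation}\label{delay}
\tau(u,c)\ge\frac{c_1p(u)}{D\delta}\quad\text{if }|c-g(u)|\le2D\delta\text{ for an old gate }g,
\end{equation}
where $c_1>0$ depends only on $Y$.

Let $E=\{\xi'\in[-D\delta,D\delta]+\frac1q\ZZ\}$. Along an orbit, $\xi'$ turns around $\RR/\frac1q\ZZ$ in steps $\delta v\le D\delta$. In each turn, the steps that start in $E$ cover $[0,D\delta]$. Averaging over long orbits gives
$$qD\delta\int v\,d\nu_j^\circ\le\int_Ev\,d\nu_j^\circ.$$
By \eqref{hit} and \eqref{delay}, for $\nu_j^\circ$-almost every $x\in E$ there is $n<T$ with
$$v(u)\le8Tp(A^nu)\le\frac{8TD\delta}{c_1}\,\tau(G'^nx).$$
Since $\int\tau\,d\nu_j^\circ\le1$, we conclude that
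$$\int v\,d\nu_j^\circ\le\frac{8T^2}{c_1q}.$$
This bound does not depend on $j$. So $\nu_j^\circ(K_j\times\TT)\to0$. By invariance and the definition of $K_j$, we get $\int\varphi_i\,d\nu_j^\circ\to0$ for each $i$. Hence every limit of $(\nu_j^\circ)$ projects to a multiple of Lebesgue measure on $\TT^2$.

\emph{Step 2: the circle.} Let $Y_N$ be obtained from $Y$ with the constant drift, so that its cocycle is $\psi+2\delta$. Fix $k\ne0$. Since $A$ is mixing, $\exp(2\pi ik(\psi+2\delta))$ is a measurable coboundary for at most one $\delta\in(0,1/|2k|)$. So it is not a coboundary when $N$ is large.

Let $\nu^\circ$ be a limit given by Step 1 for $Y_N$. The projection of $e^{2\pi ikc}\nu^\circ$ to $\TT^2$ has a bounded density $f$, and
$$f\circ A=\exp(2\pi ik(\psi+2\delta))f.$$
So $|f|$ is constant, and then $f=0$. Thus each given nontrivial Fourier coefficient vanishes for all these limits once $N$ is large. A diagonal choice from the sequences that converge to the fields $Y_N$ finishes the proof.
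\end{proof}

\section{Mixing of the Flows}

Fix $k\in\ZZ^2$ such that $R^{\mathsf T}k\ne\pm A^nk$ for all $n$. It exists because the exceptional vectors lie on lines that accumulate only on the eigenlines of $A$. Put
$$f_0(u)=\cos2\pi\langle k,u\rangle,\qquad f_\pm=f_0\pm f_0\circ R.$$
The functions $f_0\circ A^n$ and $f_0\circ RA^n$ are mutually orthogonal. So every nonzero combination of $f_+$ and $f_-$ has positive asymptotic variance, and its Birkhoff sums satisfy the invariance principle \cite{DPh}.

Let $\omega(u,s,c)=f_-(u)b(s)$, where $b$ is an even bump function with integral one, supported in $|s|<\frac1{16}$. Then $\omega\circ\sigma=-\omega$. For $Y\in\cY$ and $\lambda\ne0$ consider the field
$$\hat Y=Y+\lambda\omega\,\partial_\theta\quad\text{on }P\times\TT.$$

The map $G$ commutes with the rotations $x\mapsto x+\vartheta$ of the coordinate $c$. On $\cL=\{\xi\in\frac1q\ZZ\}$ it is an extension of $A$ by the cyclic group of order $q$. So there is an invariant set $\cK\subset\cL$, of positive measure in $\cL$, whose rotations $\cK+\vartheta$ are the ergodic components of $G$.

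We need the stable and unstable curves of $\hat Y$. By Gronwall's inequality there is $c_2$ such that $\tau$ is finite and $e^{c_2\tau(x)}$-Lipschitz on the ball of radius $e^{-c_2\tau(x)}$ about $x$. For almost every $x$ we have $\tau(G^nx)=o(|n|)$. Moreover, the distance from $A^nu$ to the boundaries of the discs that define $\phi$ and $e$ decays at most polynomially. Let $x'$ have the same $\xi$ as $x$, with $u'-u$ a sufficiently short stable vector. Then $\xi(G^nx')=\xi(G^nx)$ for all $n\ge0$, and the series
$$(t'-t,\theta'-\theta)=\sum_{n\ge0}\big(\Theta(G^nx')-\Theta(G^nx)\big),\qquad\Theta=\Big(\tau,-\frac\lambda2(f_-+f_-\circ A)\Big),$$
converges exponentially to a continuous function of $x'$.

The points $\hat Y^{t'}(x',\theta')$ form the \emph{local stable curve} of $\hat Y^t(x,\theta)$. It shrinks exponentially under the flow. Local unstable curves are defined likewise. These curves are graphs over segments and are permuted by the translations in $(t,\theta)$. So the conditional measures on them are given by length in $u$. The Borel--Cantelli lemma gives the following fact.

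\begin{quote}
$(*)$ Suppose that the $r$-neighborhood of the boundary of a partition $X$ has measure $O(r)$. Then for almost every point, its local unstable curve lies in one atom of $X_{\le-n}$ for large $n$, and a neighborhood of the point in this curve lies in one atom of $X_{\le0}$.
\end{quote}

\begin{proposition}\label{components}
Fix $\lambda\ne0$. A dense set of fields $Y\in\cY$ has the following property. For almost every ergodic component of $G$, the flow of $\hat Y$ is Bernoulli with respect to the product $\nu$ of the suspension of this component with Lebesgue measure on $\TT$.
\end{proposition}

\begin{proof}
Add to the density of $\Phi_*m$ a small multiple of $f_0$ times a bump function on $\frac1{16}<s<\frac18$, and extend by symmetry. By Proposition \ref{moser} we get fields $Y_a\in\cY$, tending to $Y$ as $a\to0$, with the same $G$ and with return time $\tau+a(f_0+f_0\circ RA)$. The function in parentheses is cohomologous to $f_+$. Fix a typical component. We show that the conclusion holds on it for all but at most one $a$. The proposition then follows from Fubini's theorem.

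\emph{Step 1: the K-property.} Choose $x$ at random in the component, and $\ell_1,\ell_2$ uniformly in $[\ell,2\ell]$. Consider the four points with the same $\xi$ as $x$ that lie over the corners of the rectangle $u+[0,\ell_1]\times[0,\ell_2]$, in the coordinates $(y_1,y_2)$. For a function $f$, let $\Delta_f$ be the sum over $n\in\ZZ$ of the alternating sums of $f\circ G^n$ at these points.

As $\ell\to0$, with probability tending to one, the four points lie in the component and the four sides lift to local stable and unstable curves. Going around them translates $(t,\theta)$ by
$$\Delta=(\Delta_\tau+a\Delta_{f_+},-\lambda\Delta_{f_-}),$$
and $\Delta\to0$ in probability.

For a smooth function $f$ of $u$, the $n$-th alternating sum is the integral of $\partial_1\partial_2f$ over the $n$-th image of the rectangle. It is also $O(\Lambda^{-|n|}\ell)$. Therefore
$$\frac{\Delta_f}{\ell_1\ell_2}=\sum_{\Lambda^{|n|}\ell\le1}(\partial_1\partial_2f)(A^nu)+O(1).$$
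The operator $\partial_1\partial_2$ is invertible on the span of $f_\pm$. So the central limit theorem gives
\begin{equation}\label{nonzero}
\operatorname{Prob}(\Delta_f=0)\to0\quad\text{for every nonzero combination $f$ of }f_+,f_-.
\end{equation}

Let $\varphi$ be a bounded function that is measurable for the Pinsker $\sigma$-algebra. Up to null sets it is constant on stable manifolds and on unstable manifolds \cite[Theorem B]{LY}. The translations of $\RR\times\TT$ that preserve $(t,\theta)\mapsto\varphi(\hat Y_a^t(x,\theta))$ almost everywhere form a closed subgroup. This subgroup is $G$-invariant, hence independent of $x$. It contains $\Delta$ with probability tending to one.

If $\varphi$ is not constant, the subgroup is proper, so near zero it lies in a line. By \eqref{nonzero} there is then a constant $b_a$ such that $\Delta_\tau+a\Delta_{f_+}=b_a\Delta_{f_-}$ with probability tending to one. Subtracting two such relations contradicts \eqref{nonzero}. So the K-property fails for at most one $a$.

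\emph{Step 2: the Bernoulli property.} We follow Ornstein and Weiss \cite{OW}. Let $X$ be a partition as in $(*)$, for the time-one map and the measure $\nu$. Such partitions exist with arbitrarily small diameter. Cover all but a small part of the space by finitely many disjoint boxes. In each box $\xi$ is constant, $(t,\theta)$ ranges over a square of small side $\ep$, and $(y_1,y_2)$ ranges over a much smaller square. Then, for most points, both local curves cross the box completely in the $y$-directions. By Hopf's argument the component is a union of such curves, up to null sets.

Take $n$ large and $n'\ge n$ arbitrary. By $(*)$ and the K-property, most atoms $E$ of $X_{-n'}^{-n}$ have two properties. The measure $\nu(\cdot\mid E)$ gives the boxes almost the same weights as $\nu$ does. It is also carried mostly by complete unstable crossings contained in $E$, and on these $y_1$ is uniformly distributed.

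So we can couple $\nu(\cdot\mid E)$ with $\nu$ in such a way that, with probability close to one, the two points lie in the same box and have the same $y_1$. The first point is then obtained from a point on the stable curve of the second by a translation of size $O(\ep)$ in $(t,\theta)$. These translations commute with the flow. So after a time that depends only on the second point, the two orbits stay $O(\ep)$-close. Their $X$-names then disagree with frequency $O(\ep)$. Hence $X$ is very weak Bernoulli.
\end{proof}

The next proposition makes the invariant functions of a flow random. From now on the constants in $O(\ep)$ are absolute.

\begin{proposition}\label{wait}
Let $Y\in\cY$ with $m(Z(Y))<\ep$, and let $X$ be an observable on $P$ that is invariant under its flow. There are $Y'\in\cY$ arbitrarily close to $Y$ such that $\df(Y'^t,X)=O(\ep)$ for every $t>0$.
\end{proposition}

\begin{proof}
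\emph{Step 1: a tower.} The Pinsker $\sigma$-algebra of $G|_\cL$ is independent of the K-factor $A$. So the measures of its sets are multiples of $\frac1q$, and it has finitely many atoms, say $p$. The rotation by $\frac1q$ permutes them transitively and commutes with $G$. Hence $G^q$ preserves each atom and is a K-automorphism on it. Fix an atom $\cK_0\subset\cK$.

Apply Lemma \ref{drift} with the constant drift, where $L=1/(2\delta)$ is a large multiple of $q^2$. The new return map is $G'x=Gx+\frac1L$. Up to a null set, $\TT^3$ is a tower for $G'$ of height $pL/q$ over the set $\cK_0+[0,\frac1L)$. For $x_0\in\cK_0$ and $0\le\vartheta_0<\frac1L$, give the point $G'^n(x_0+\vartheta_0)$ the \emph{phase}
$$\vartheta=\vartheta_0+\frac nL\in\RR/\tfrac pq\ZZ.$$
This point lies in $\cK+\vartheta$. The phase passes $i/q$ at the point $x_i+\vartheta_0$, where
$$x_i=G^{iL/q}x_0+\frac iq\in\cK_0+\frac iq.$$

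Off $Z(Y)$, the observable $X$ depends only on the component, so it defines a measurable function of $\vartheta$. Divide the circle of phases into finitely many arcs, on which this function is constant up to a small error. Arrange that each arc contains at most one multiple of $\frac1q$, and not as an endpoint. Let $J(z)$ be the arc that contains the phase of the last crossing of the section by the $Y'$-orbit of $z$. For large $L$, the observable $X$ equals a function of $J$ outside a set of measure $2\ep$.

\emph{Step 2: the choice of the density.} By (b) there is a small disc $O$ on which $e=g$ for some gate $g$. Fix a small $w_*>0$ such that $w_*/m(P\setminus Z(Y))$ is irrational. In the plateau of this gate take the tube $\{u\in O,\ 0\le y<2\}$, over a subinterval of the second half of $I_0$. Choose $\varrho$ within $\eta$ in $L^1$ of a density that spreads the mass $w_*\operatorname{area}(O)$ uniformly over the tube, and puts all the remaining mass of the opened plateaus on the plateaus of the new gates.

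The time that an excursion spends outside $Z(Y)$ tends to $\tau$ almost everywhere as $L\to\infty$. Its integral is at most $\int\tau$, so it also converges in $L^1$. Thus, up to an $L^1$ error $O(\eta)+o(1)$, the new return time is $\tau$ plus a delay $Lw_*$ for each passage through the tube or its image under $\sigma$.

The tube is entered from the points with $u\in O$ and $0\le\xi<\frac1L$, and we have $\xi\circ\sigma=-\xi$. So the delays occur when the phase passes $i/q$, and they amount to $Lw_*W(x_i)$, where
$$W=\one_{O'}+\one_{O'}\circ\sigma G^{-1},\qquad O'=\{(u,e(u)):u\in O\}.$$
The function $W$ on $\cL$ does not depend on $L$ or $\eta$.

Let $\bar\tau(\vartheta)$ be the mean of $\tau$ on $\cK+\vartheta$. By the ergodic theorem, $\tau-\bar\tau$ is close in $L^1$ to $f\circ G-f$ for a bounded $f$. For large $L$ it is therefore close to $f\circ G'-f$. It follows that the duration of a visit to an arc $\mathfrak a$, divided by $L$, is
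\begin{equation}\label{sojourn}
\int_{\mathfrak a}\bar\tau\,d\vartheta+w_*W(x_i),
\end{equation}
where the second term is present only if $i/q\in\mathfrak a$. The error in \eqref{sojourn} tends to zero in mean over the base of the tower, as $L\to\infty$ and then $\eta\to0$.

\emph{Step 3: the limit process.} By the K-property, the sequence $(W(x_i))$ converges in distribution and in entropy, as $L\to\infty$, to a sequence of independent variables whose laws have period $p$. Use these variables in \eqref{sojourn}, with no error. This defines a special flow over a Bernoulli shift, with one symbol for each turn of the phase, and an observable $J$ on it.

Since $O$ is small, the roof takes the value $\frac pq\int\tau=\frac pq\,m(P\setminus Z(Y))$. It also takes this value plus a positive multiple of $w_*$. So this flow is Bernoulli by Proposition \ref{ornstein}(3).

Fix a mesh $t_0$ much smaller than $w_*$ and than $\ep$ times the length of every arc. Sample $J$ at the times $nt_0L$ along the flow of $Y'$ on $P\setminus Z(Y')$. By Step 2 this process converges in distribution to the limit flow sampled at the times $nt_0$.

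The samples record every visit to an arc, and its rescaled duration up to $t_0$. By \eqref{sojourn} they determine each $W(x_i)$, with an error probability that tends to zero. By Fano's inequality and Abramov's formula, the lower limit of the entropy of the sampled process is at least $t_0$ times the entropy of the limit flow. So the sampled process converges in $\bar d$, by Proposition \ref{ornstein}(2), and its defect becomes less than $\ep$.

At any given time, $J$ differs from the preceding sample with probability $O(\ep)$. Also $m(Z(Y'))<\ep$. Hence $\df(Y'^t,J)=O(\ep)$ for every $t>0$, and the same holds for $X$.
\end{proof}

\section{A Space of Diffeomorphisms}

Let $C=\TT\times\TT^{d-7}$, with the involution $\gamma^*=\gamma+(\frac12,0)$. Put
$$B=(P\times C)/\big((z,\gamma)\sim(\sigma z,\gamma^*)\big),\qquad M=B\times\TT^2.$$
Then $M$ is a closed connected manifold of dimension $d$. Let $\mu$ be the volume induced by Lebesgue measure. We write $\theta=(\theta_1,\theta_2)\in\TT^2$, and $R_\alpha$ for the rotation by $\alpha$. We regard $\hat Y=Y+\lambda\omega\,\partial_{\theta_1}$ as a field on $P\times\TT^2$. Fix $h>0$ and put $\rho_0=h/\ln\Lambda$.

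\begin{definition}
Let $Y\in\cY$, $\lambda\ne0$ and $\alpha\in\TT^2$. Let $\rho\in C^\infty(C)$ satisfy $\rho(\gamma^*)=-\rho(\gamma)$ and $\int|\rho|=\rho_0$. The \emph{model} with these data is
$$F(z,\theta,\gamma)=\big(R_\alpha\hat Y^{\rho(\gamma)}(z,\theta),\gamma\big).$$
It is well defined on $M$ because $\sigma$ reverses $\hat Y$. Let $\cA$ be the set of conjugates of models by volume preserving diffeomorphisms, and let $\overline\cA$ be its closure in the group of $C^\infty$ diffeomorphisms.
\end{definition}

The space $\overline\cA$ is nonempty and completely metrizable.

\begin{lemma}\label{entropy}
We have $h(F)=h$ on $\cA$ and on a residual subset of $\overline\cA$. For every observable $X$, the function $F'\mapsto h(F',X)$ on $\overline\cA$ is continuous at each point of $\cA$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}, a model has entropy $\rho_0\ln\Lambda=h$. By upper semi-continuity, $h(F')\ge h$ on $\overline\cA$, and the sets $\{h(F')<h+\frac1j\}$ are open and dense.

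Let $F\in\cA$ and $\eta>0$. Take a partition $Q$ that refines $X$ and is as in Proposition \ref{yomdin}. Then $h(F',Q)\ge h-\eta\ge h(F,Q)-\eta$ near $F$. Both $h(F',X)$ and
$$h(F',Q)-h(F',X)=\inf_n\tfrac1nH(Q_1^n\mid X_1^n)$$
are infima of continuous functions of $F'$. So $h(\cdot,X)$ is upper semi-continuous, and its lower limit at $F$ is at least $h(F,X)-\eta$.
\end{proof}

\begin{lemma}\label{base}
Let $F$ be a model with rational $\alpha$, and let $\cU$ be a neighborhood of $F$. There is $\eta>0$ with the following property. Let $k$ be a volume preserving diffeomorphism of $C\times\TT$ that commutes with $*$ and $R_{\alpha_2}$. Put
$$\bar\rho(\gamma)=\int\rho(k(\gamma,t))\,dt,$$
and suppose that $\int|\bar\rho|>\rho_0-\eta$. Then $\cU$ contains a map $HF'H^{-1}$ such that
\begin{enumerate}
\item $F'$ is a model with the same $Y$ and $\lambda$, with irrational $\alpha_2'$, and with $\rho'$ a positive multiple of $\bar\rho$;
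\item $H$ acts by $k$ on $(\gamma,\theta_2)$, and by volume preserving maps on the fibers with coordinates $(z,\theta_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=\rho_0/\int|\bar\rho|$ and $\rho'=a\bar\rho$. Take $\alpha_1'=\alpha_1$ and a Diophantine number $\alpha_2'$. The equation
$$f(\gamma,t+\alpha_2')-f(\gamma,t)=a\rho(k(\gamma,t))-a\bar\rho(\gamma)$$
has a smooth solution that is odd under $*$. Let $H$ act on the fiber over $(\gamma,\theta_2)$ by $\hat Y^{f(\gamma,\theta_2)}$. Then $HF'H^{-1}$ acts on $C\times\TT$ by $kR_{\alpha_2'}k^{-1}$, and on the fibers by $R_{\alpha_1}\hat Y^{a\rho(\gamma)}$. It lies in $\cU$ if $\eta$ is small and $\alpha_2'$ is close enough to $\alpha_2$.
\end{proof}

To keep the entropy, $k$ must respect the sign of $\rho$. For every $\eta>0$ there is a connected open set $U\subset C$ such that
\begin{equation}\label{half}
U\cap U^*=\emptyset,\qquad U\cup U^*\text{ has full measure},\qquad2\int_U\rho>\rho_0-\eta.
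\end{equation}
Indeed, take finitely many disjoint small closed balls that almost fill $\{\rho>0\}$. Since $\d C\ge2$, a diffeomorphism commuting with $*$ moves them all into $(0,\frac12)\times\TT^{d-7}$. Let $U$ be the preimage of this set.

\begin{lemma}\label{equi}
Let $\varphi$ be a continuous $*$-invariant function on $C\times\TT$, and $\ep>0$. In Lemma \ref{base} one can choose $k$ so that
$$\Big|\int\varphi(k(\gamma,t))\,dt-\int\varphi\Big|<\ep\quad\text{for every }\gamma\in C.$$
\end{lemma}

\begin{proof}
Take $U$ as in \eqref{half}, and a small $r>0$. The complement of $U\cup U^*$ is a closed null set. So there is a continuous $b\ge0$, equal to $1$ near this set, whose mean over every $r$-ball is as small as we wish. Choose a smooth closed curve $v(t)$ in the $r$-ball about $0$, so well distributed that $\int b(\gamma+v(t))\,dt$ is small for every $\gamma$. Then there is a compact $K\subset U$ such that every curve $\gamma+v(t)$ spends almost all its time in $K\cup K^*$.

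Apply Lemma \ref{loop} to $U$, $K$ and $f=\int\varphi(\cdot,t)\,dt$, and extend the loop by symmetry. Put $k_t(\gamma)=h_{nt}(\gamma+v(t))$ with $n$ large. By \eqref{fast}, $\int f(k_t\gamma)\,dt$ is uniformly close to $\int f$. Now set $k(\gamma,t)=(k_{n't}\gamma,t)$, where $n'$ is a large multiple of the denominator of $\alpha_2$, and use \eqref{fast} again.

The symmetric difference of $k_tU$ and $U$ has the same measure as that of $U+v(t)$ and $U$. So for small $r$ we get $\int|\bar\rho|\ge2\int_U\bar\rho>\rho_0-\eta$.
\end{proof}

\section{Unique Ergodicity}

Proposition \ref{select} concerns flows, while a model samples a flow at discrete times. The next lemma rules out resonances. The group $\RR\times\TT^2$ acts on $P\times\TT^2$ by $\hat Y^t$ and the rotations.

\begin{lemma}\label{nonres}
Fix $Y$, $\lambda$ and a minimal rotation $R_\alpha$. The following holds for all but countably many $r$. Let $\nu$ be an invariant probability of $R_\alpha\hat Y^r$, and let $\bar\nu=\nu_P\times d\theta$ be the average of its images under $[0,r]\times\TT^2$. If $\nu_P$ is a multiple of $m$ on $P\setminus Z(Y)$, then $\nu=\bar\nu$.
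\end{lemma}

\begin{proof}
The flow $\hat Y^t$ has countably many eigenfrequencies $a$ on $L^2(m\times d\theta)$. Exclude $r=0$, and all $r$ such that $ra+\langle k,\alpha\rangle\in\ZZ$ for some such $a\ne0$ and some $k\in\ZZ^2$. By the spectral theorem, every $L^2$ function invariant under $R_\alpha\hat Y^r$ is then invariant under the whole group.

Let $f$ be continuous, with Birkhoff averages $f_n$, and let $g$ belong to the group. Then $f_n\circ g-f_n\to0$ in $L^2(m\times d\theta)$. The same holds pointwise on $Z(Y)\times\TT^2$, and therefore in $L^1(\bar\nu)$. Averaging over $g'\in[0,r]\times\TT^2$, we get
$$\int\Big|\int(f\circ g-f)\,d(g'_*\nu)\Big|\,dg'\le\int|f_n\circ g-f_n|\,d\bar\nu\to0.$$
By continuity in $g'$, the measure $\nu$ is $g$-invariant.
\end{proof}

\begin{proposition}\label{ue}
The uniquely ergodic maps are residual in $\overline\cA$.
\end{proposition}

\begin{proof}
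Let $\varphi\in C(M)$ with $|\varphi|\le1$ and $\int\varphi\,d\mu=0$, and let $\ep>0$. Consider the condition that $|\int\varphi\,d\nu|<11\ep$ for every invariant probability $\nu$. It is open, so it suffices to approximate any model $F$ by elements of $\cA$ that satisfy it.

We may repeatedly replace $F$ by maps arbitrarily close to it, and replace a pair $(HF'H^{-1},\varphi)$ by $(F',\varphi\circ H)$. In particular, we take $\alpha$ rational before each conjugation. Let $\bar\varphi(\gamma)$ denote the mean of the current $\varphi$ over $P\times\{\gamma\}\times\TT^2$.

\emph{Step 1.} Apply Lemmas \ref{base} and \ref{equi} to $\iint\varphi\,dm\,d\theta_1$. We may then assume that $|\bar\varphi|<\ep$ everywhere.

\emph{Step 2: a region where the flow cancels.} Let $s_0:\TT\to\RR$ be a smooth function that goes through $0,\frac12,1,\frac12,0$, with the same flat profile on each quarter of the circle. Its distribution modulo one is invariant under adding $\frac12$. Let $b$ be a bump function on $\TT^{d-7}$ with very small support, equal to $1$ on an open set. Write $\gamma=(\gamma_1,\gamma_2)$, and let $n$ be the denominator of $\alpha_2$. Apply Lemma \ref{base} with
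$$k(\gamma_1,\gamma_2,t)=\big(\gamma_1+b(\gamma_2)s_0(nt),\gamma_2,t\big).$$
Here $\bar\rho=\rho$ where $b=0$, and $\bar\rho=0$ where $b=1$. Also $H$ preserves $\gamma_2$. So we may assume that $\rho=0$ on a nonempty open $*$-invariant set $\Gamma$ of measure $|\Gamma|<\ep$. Moreover, the mean of $\varphi$ over $P\times\Gamma\times\TT^2$ has modulus less than $\ep$, and $\int|\bar\varphi|<2\ep$.

\emph{Step 3: the zero set.} By Lemma \ref{shrink} we may assume that $m(Z(Y))<\ep|\Gamma|$. A second application of that lemma gives a compact set $K\subset\operatorname{int}Z(Y)$. Let $\Omega\subset B$ be the image of
$$(P\times\Gamma)\cup(\operatorname{int}Z(Y)\times C).$$
It is open and connected, and its volume is less than $2\ep$. On $\Omega\times\TT^2$ we have $F=\operatorname{id}\times R_\alpha$, and the mean of $\varphi$ has modulus less than $2\ep$.

Apply Lemma \ref{loop} to $\Omega$, the image of $K\times C$, and the function $\int\varphi\,d\theta$. Let $n$ be a large multiple of the denominator of $\alpha_2$. The map that acts on $B\times\{\theta\}$ by $h_{n\theta_2}$ commutes with $F$. Compose $\varphi$ with this map, and then replace $Y$ by a nearby field whose zero set is $K$. By \eqref{fast} we now have
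\begin{equation}\label{trap}
\Big|\int\varphi(z,\theta,\gamma)\,d\theta\Big|<3\ep\ \text{ on }Z(Y)\times C,\qquad\int|\bar\varphi|<6\ep.
\end{equation}

\emph{Step 4: the remaining orbits.} Perturb $\alpha$ so that $R_\alpha$ is minimal, and perturb $\rho$ to a trigonometric polynomial. Then Lemma \ref{nonres} applies to $r=\rho(\gamma)$ for almost every $\gamma$.

Let $F_j$ be the model with the field $Y_j$ of Proposition \ref{select} and with rational $\alpha^{(j)}\to\alpha$. Let $\Xi_j(\gamma)$ be the maximum of $|\int\varphi\,d\nu|$ over the $F_j$-invariant probabilities on the fiber over $\gamma$. This function is upper semi-continuous.

Take such measures for $j\to\infty$. Their averages along the flow project to invariant measures of $Y_j$. So for almost every $\gamma$, every limit has the form $\nu_P\times d\theta$, where $\nu_P$ is a multiple of $m$ off $Z(Y)$. By \eqref{trap} and $m(Z(Y))<\ep$,
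$$\limsup_j\Xi_j\le|\bar\varphi|+3\ep\quad\text{almost everywhere}.$$
Hence we can fix a large $j$ and a continuous $*$-invariant function $f>\Xi_j$ with $\int f<10\ep$. All invariant probabilities of $F_j$ satisfy
$$\Big|\int\varphi\,d\nu\Big|<\int f(\gamma)\,d\nu.$$
The same is then true for all maps in a neighborhood $\cU$ of $F_j$.

\emph{Step 5.} Apply Lemmas \ref{base} and \ref{equi} to $F_j$, $\cU$ and $f$. The resulting map has the factor $kR_{\alpha_2'}k^{-1}$, with $\alpha_2'$ irrational. So all its invariant probabilities satisfy $\int f\,d\nu<11\ep$.
\end{proof}

\section{Bernoulli Property}

We first show that if $X$ has small defect relative to a periodic factor, then it is enough to make one observable of this factor random.

\begin{lemma}\label{transfer}
Let $F\in\cA$, and let $\cZ$ be an invariant $\sigma$-algebra on which some power $F^p$ acts trivially. Suppose that $\df(F,X\mid\cZ)<\ep$. Then there are a $\cZ$-measurable observable $S$ and a neighborhood $\cU$ of $F$ in $\overline\cA$ such that
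$$\df(F',X\mid\cZ')\le3\ep+\df(F',S\mid\cZ')$$
for every $F'\in\cU$ and every $F'$-invariant $\sigma$-algebra $\cZ'$ of zero entropy.
\end{lemma}

\begin{proof}
By Lemma \ref{converse} and convexity, there are a multiple $n$ of $p$, a $\cZ$-measurable observable $S$, and laws $\nu_a$ indexed by the values of $S$, such that
\begin{equation}\label{predict}
\EE\,\bar d\big(\law(X_1^n\mid Q_{\le0}),\nu_{S_0}\big)<2\ep,\qquad Q=(X,S).
\end{equation}
Refining $S$, we may assume that $F$ permutes its atoms.

The mutual information of $Q_1^n$ and $Q_{\le0}$ given $Q_{-l}^0$ is $H(Q_1^n\mid Q_{-l}^0)-nh(F,Q)$. It is small for large $l$. By Lemma \ref{entropy} it stays small for $F'$ near $F$. By Pinsker's inequality, the left side of \eqref{predict} is therefore continuous at $F$. So \eqref{predict} holds for all $F'$ near $F$. For such $F'$ we may also assume that each of $S_1,\dots,S_n$ determines $S_0$ with very small error, and that $H(S_n\mid S_0)$ is very small.

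Fix such an $F'$. Since $\cZ'$ has zero entropy, adding it to $Q_{\le0}$ does not change the conditional law in \eqref{predict}. We couple block by block, with fresh randomness each time. This gives blocks $\hat X_0,\dots,\hat X_{N-1}$ whose concatenation differs from $X_1^{nN}$ in an expected proportion less than $2\ep$. The law of $\hat X_j$, given $\cZ'$, $Q_{\le jn}$ and the earlier blocks, is $\nu_{S_{jn}}$.

Put $\mathbf S=(S_{jn})_{j<N}$. For every sequence $\mathbf a=(a_j)$, this construction gives
$$\operatorname{Prob}(\hat X=\cdot\,,\ \mathbf S=\mathbf a\mid\cZ')\le\bigotimes_j\nu_{a_j}.$$
So the relative entropy of $\law(\hat X\mid\mathbf S,\cZ')$ with respect to $\bigotimes_j\nu_{S_{jn}}$ has expectation at most
$$H(\mathbf S)\le H(S_0)+NH(S_n\mid S_0).$$
By \eqref{marton}, at a very small cost in $\bar d$ we may take the blocks $\hat X_j$ to be independent given $\mathbf S$ and $\cZ'$, with laws $\nu_{S_{jn}}$.

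Finally, given $\cZ'$, couple $S_1^{nN}$ with a word whose law lies in $\cP_{n'}$. For some $i\in\{1,\dots,n\}$, the mean error at the places $jn+i$ is at most the overall mean error. Read off $S_{jn}$ from the letter of this word at the place $jn+i$, and use it to draw $\hat X_j$. The resulting law lies in $\cP_{n+n'}$. This gives the inequality.
\end{proof}

The last deterministic factor to be removed is the rotation in $\theta_2$. Let $\kappa_Y(z)$ be the asymptotic number of crossings of the section, per unit time, by the $Y$-orbit of $z$. Its mean is $1$.

\begin{lemma}\label{rate}
Every $Y\in\cY$ is a limit of fields $Y'\in\cY$ with $\|\kappa_{Y'}-1\|_1\to0$.
\end{lemma}

\begin{proof}
By Lemma \ref{shrink} we may assume that $m(Z(Y))<\eta<\frac12$. The value $\kappa_{Y'}(z)$ is the mass of $\nu^\circ$, where $\nu$ is the ergodic component of $z$. For the limit measures in Proposition \ref{select} this mass is at most $1/(1-\eta)$. So $\kappa_{Y_j}\le1+2\eta$ almost everywhere for large $j$. Since the mean is $1$, we get $\|\kappa_{Y_j}-1\|_1\le4\eta$.
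\end{proof}

\begin{lemma}\label{twist}
Let $S$ be a step function of $\theta_2$, and $\ep>0$. There is $\eta>0$ with the following property. Let $F$ be a model for which $\kappa=|\rho|\kappa_Y/\rho_0$ satisfies $\|\kappa-1\|_1<\eta$. Then $F$ is a limit of maps $F_j\in\cA$ with $\df(F_j,S)=O(\ep)$.
\end{lemma}

\begin{proof}
Define $F_j$ like $F$, with $\hat Y$ replaced by
$$Y+\lambda\omega\,(\partial_{\theta_1}+j^{-1}\partial_{\theta_2}).$$
Then $F_j\to F$. An element of $\mathrm{SL}(2,\ZZ)$ that sends $(j,1)$ to $(1,0)$ conjugates $F_j$ to a model with parameter $\lambda/j$. So $F_j\in\cA$.

Represent points of $M$ with $\rho(\gamma)\ge0$. Fix a Markov partition of $A$. The function $f_-$ is cohomologous, by a bounded function, to a function $f'$ of the present and past symbols \cite{Bow}. So there is $\theta'=\theta_2+O(1/j)$, with a correction that depends only on $(z,\gamma)$, that evolves as follows. One iterate of $F_j$ adds to $\theta'$ the number $\alpha_2$, plus $\lambda/j$ times the sum of $f'$ over the crossings made in that iterate. Replacing $S(\theta_2)$ by $S(\theta')$ changes the defect by $o(1)$.

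Let $Q(z,\gamma)$ list the symbols seen at the crossings of the last iterate. Let $\cG$ be generated by $\gamma$, $Q_{\le0}$ and $\theta'$. It contains the past of $\theta'$. Note that $\gamma$ and $Q_{\le0}$ do not depend on $j$, that they determine $\kappa$, and that $\theta'$ is independent of $(z,\gamma)$.

Condition on $\cG$, where $\kappa>0$. By $(*)$, the law of $u$ at the next crossing is a mixture of absolutely continuous measures on unstable segments. The invariance principle holds for such measures: thicken the segments in the stable direction, which changes Birkhoff sums by a bounded amount, and apply \cite{Zw}. So there are numbers $n_j$, proportional to $j^2$, such that conditionally on $\cG$ the path
$$t\mapsto\theta'_{\lfloor n_jt\rfloor}-\theta'_0-\lfloor n_jt\rfloor\alpha_2$$
converges in law to $\sqrt\kappa$ times a standard Brownian motion.

Choose $t_1$ so that a Brownian motion on $\TT$, from any starting point, can be coupled with a stationary one $\mathbf b$ in such a way that they differ on an expected proportion less than $\ep$ of $[0,t_1]$. Choose $r$ so that the $r$-neighborhood of the discontinuities of $S$ has measure less than $\ep$. Let $\eta$ be small in terms of $t_1$, $r$ and $\ep$. For large $j$, the path above can then be coupled within distance $r$ of a standard Brownian motion on $[0,t_1]$, except with average probability $\ep$.

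Each $\mathbf b(t)$ is uniformly distributed. So the word $(S(\theta'_i))_{1\le i\le n_jt_1}$ has conditional law within $O(\ep)$, on average, of the fixed law of the word $(S(\mathbf b(i/n_j)+i\alpha_2))_i$. Apply \eqref{vwb}.
\end{proof}

\begin{proposition}\label{bern}
For every observable $X$, the maps with $\df(F,X)=0$ are residual in $\overline\cA$.
\end{proposition}

\begin{proof}
By Lemma \ref{transfer} with trivial $\cZ$ and $\cZ'$, a bound on the defect at a point of $\cA$ persists, up to a factor $3$, in a neighborhood. Since $X$ is arbitrary, it suffices to approximate a model $F$ by elements of $\cA$ for which $X$ has defect $O(\ep)$.

\emph{Step 1.} We may assume that $\alpha$ is rational with denominator $p$, and that $\rho\ne0$ almost everywhere. We may also assume that $m(Z(Y))<\ep$ and that $Y$ is as in Proposition \ref{components}. Identify $M$ with $P\times\{\rho>0\}\times\TT^2$ up to a null set.

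Let $\cZ_0$ consist of the $F^p$-invariant sets. The ergodic components of $F^p$ are Bernoulli or single points. So $\df(F,X\mid\cZ_0)=0$. Lemma \ref{transfer} gives an observable $S$ and a neighborhood of $F$. Outside a set of measure $2\ep$, the observable $S$ is a function of $(\gamma,\theta_2)$ and of an observable on $P$ that is invariant under the flow of $Y$.

Replace $Y$ by the field from Proposition \ref{wait}, staying in this neighborhood, and call the new model $F_1$. Let $\cZ_1$ be generated by $(\gamma,\theta_2)$. Then $\df(F_1,S\mid\cZ_1)=O(\ep)$, and hence
$$\df(F_1,X\mid\cZ_1)=O(\ep).$$
Apply Lemma \ref{transfer} again, to $F_1$ and $\cZ_1$. We get a $*$-invariant observable $S'$ on $C\times\TT$ and a neighborhood $\cU$ of $F_1$. It remains to find a map in $\cU\cap\cA$ for which $S'$ has defect $O(\ep)$.

\emph{Step 2.} Take $U$ as in \eqref{half}, with a small $\eta$. Partition $U\times(0,\frac1p)$ according to the values of $(S'(\gamma,t+i/p))_{0\le i<p}$. The measures of the atoms do not depend on $U$. Cut $(0,\frac1p)$ into intervals $I$ of proportional lengths. Take a measure preserving bijection $k$ of $U\times(0,\frac1p)$ that sends each $U\times I$ onto the corresponding atom. By subdividing the atoms and the intervals, arrange that $\rho\circ k$ is within $\eta$ of a function of $t$ alone. Extend $k$ to commute with $*$ and $R_{1/p}$.

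Then $S''=S'\circ k$ is a step function of $t$ that depends on neither $U$ nor $\eta$. Moreover, $|\bar\rho|$ is within $O(\eta)$ of $\rho_0$. By Proposition \ref{moser}(2), we can replace $k$ by a diffeomorphism with the same symmetries such that
$$S'\circ k=S''\text{ outside a set of measure }\ep,\qquad\big\||\bar\rho|-\rho_0\big\|_1=O(\eta).$$

\emph{Step 3.} The choices are made in the following order. Lemma \ref{twist} for $S''$ fixes a precision for $\kappa$. By Lemma \ref{rate} we perturb $Y$, staying in $\cU$, until $\kappa_Y$ is close enough to $1$ in $L^1$. Then we take $\eta$ small in Step 2 and apply Lemma \ref{base}. This gives $HF'H^{-1}\in\cU$, where $F'$ satisfies the hypothesis of Lemma \ref{twist}.

That lemma gives $F''\in\cA$ with $HF''H^{-1}\in\cU$ and $\df(F'',S'')=O(\ep)$. Since $S'\circ H=S'\circ k$, we obtain $\df(HF''H^{-1},S')=O(\ep)$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Take an increasing sequence of finite partitions $X^{(j)}$ that generates the Borel $\sigma$-algebra of $M$. By Lemma \ref{entropy}, Propositions \ref{ue} and \ref{bern}, and Baire's theorem, some $F\in\overline\cA$ is uniquely ergodic, has entropy $h$, and satisfies $\df(F,X^{(j)})=0$ for all $j$. It preserves $\mu$, so $\mu$ is its only invariant probability. Each $X^{(j)}$ generates a Bernoulli factor. By Proposition \ref{ornstein}(1), $(M,\mu,F)$ is isomorphic to the Bernoulli shift of entropy $h$. \qed

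\end{document}
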